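\documentclass[reqno]{amsart}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\bH}{\bar H}
\newcommand{\bM}{\bar M}
\newcommand{\bF}{\bar F}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\title[Self-similar touchdown in a free boundary problem for MEMS]
{Stable self-similar touchdown of a membrane in the free boundary model of electrostatic MEMS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The touchdown singularity is studied for the parabolic free boundary problem which couples the deflection of a membrane to the electrostatic potential beneath it. For every positive aspect ratio and every positive voltage, a nonempty open set of initial values is shown to lead to touchdown at a single point with an explicit self-similar shape. The gap closes like $(T-t)^{1/4}$, the final profile is a square root cusp, and the electrostatic force concentrates into a Dirac mass. It is also shown that no solution follows the touchdown law of the small aspect ratio model, whose exponents are $1/3$ and $2/3$.
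\end{abstract}

\keywords{MEMS, free boundary problem, touchdown, self-similarity, Liouville theorem}
\subjclass[2020]{35R35, 35B44, 35C06, 35B53, 74F15}

\maketitle

\section{Introduction}

Many microelectromechanical systems (MEMS), such as switches, valves, and pumps, are driven by electrostatic attraction. In the basic device a conducting membrane is stretched above a grounded plate and is drawn toward it when a voltage is applied. If the attraction overcomes the tension, the membrane hits the plate in finite time. This touchdown is what closes a switch and what ruins a sensor, and much of the mathematical theory of MEMS is devoted to it, see \cite{EGG, LW17, PB}.

We work with the two-dimensional membrane model in which damping dominates inertia. Let $I:=(-1,1)$, let $\e>0$ be the aspect ratio of the device, and let $\lambda>0$ be proportional to the square of the voltage. The plate lies at $z=-1$, the membrane is the graph of $u(t,\cdot)$, and the region between them is
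$$
\Omega(u(t)):=\{(x,z)\ :\ x\in I,\ -1<z<u(t,x)\}\,.
$$
The potential $\psi$ and the displacement $u$ solve
\begin{align}
\e^2\partial_x^2\psi+\partial_z^2\psi&=0 &&\text{in }\Omega(u(t))\,,\label{P1}\\
\psi&=\frac{1+z}{1+u} &&\text{on }\partial\Omega(u(t))\,,\label{P2}\\
\partial_tu-\partial_x^2u&=-\lambda\big(\e^2|\partial_x\psi|^2+|\partial_z\psi|^2\big)\big|_{z=u} &&\text{in }I\,,\label{P3}\\
u(t,\pm1)&=0\,,\qquad u(0,\cdot)=u^0\,.\label{P4}
\end{align}

For $\e=0$ the potential is affine in $z$, and the system reduces to the small aspect ratio model
\begin{equation}\label{sar}
\partial_tu-\partial_x^2u=-\frac{\lambda}{(1+u)^2}\,.
\end{equation}
Touchdown is well understood for this equation. Its stable form, at a time $T$ and a point $a$, is
\begin{equation}\label{sarlaw}
1+u(t,a)\sim\big(3\lambda(T-t)\big)^{1/3}\,,\qquad 1+u(T,x)\sim\Big(\frac{9\lambda}{16}\,\frac{|x-a|^2}{|\log|x-a||}\Big)^{1/3}\,,
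\end{equation}
see Filippas and Guo \cite{FG}, Merle and Zaag \cite{MZ97}, and also \cite{DZ}.

The analysis of the case $\e>0$ began with the paper \cite{LW13} of Lauren\c{c}ot and Walker, who constructed steady states and proved their convergence to steady states of \eqref{sar} as $\e\to0$. The evolution problem was taken up by Escher, Lauren\c{c}ot, and Walker \cite{ELW14}. Fix $q\in(2,\infty)$ and put
$$
S_q:=\{v\in W_q^2(I)\ :\ v(\pm1)=0,\ v>-1\}\,.
$$
By \cite[Thm.~1.1]{ELW14}, each $u^0\in S_q$ gives rise to a unique maximal solution
$$
u\in C([0,T),S_q)\cap C^1([0,T),L_q(I))\,,
$$
and if $T<\infty$, then $\inf u=-1$ or $u$ is unbounded in $W_q^2(I)$. The same paper justifies \eqref{sar} as the limit $\e\to0$ on time intervals where the gap stays open. It is known that $T<\infty$ for large $\lambda$ \cite{ELW13, ELW14, LW18}, but these results do not tell which of the two singularities occurs. Touchdown is conjectured in \cite{ELW14} and observed numerically in \cite{FS}. For plates with bending stiffness, where the equation is of fourth order, it is the only possible singularity \cite{LW14, LW20}.

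\medskip

We know of no published result on the rate or the shape of touchdown in \eqref{P1}-\eqref{P4}, and thus on whether the reduction \eqref{sar} correctly describes the event it is mostly used to study. We show here that it does not, and we find the law which takes the place of \eqref{sarlaw}. Define
\begin{equation}\label{U}
U(t,x):=\frac{2^{1/4}}{\pi}\int_0^\infty\big(1-e^{k^2t-k|x|}\big)\,k^{-3/2}\,\rd k\,,\qquad t\le0\,,\ x\in\R\,.
\end{equation}
We say that a maximal solution has a \emph{needle touchdown} at $(T,a)\in(0,\infty)\times I$ if the following holds: $u$ extends continuously to $[0,T]\times\bar I$ with $u(T,x)>-1$ for $x\ne a$, it remains bounded in $W_q^2$ outside each neighborhood of $a$, and
\begin{equation}\label{needle}
\lim_{(t,x)\to(T,a)}\ \frac{1+u(t,x)}{\sqrt{\lambda\e}\ U(t-T,x-a)}=1\,.
\end{equation}

\begin{thm}\label{A}
Let $\e>0$ and $\lambda>0$. The set $\mathcal N$ of initial values $u^0\in S_q$ leading to a needle touchdown is nonempty and open in $S_q$. Its closure in $C(\bar I)$ contains every $v\in C(\bar I)$ with $v(\pm1)=0$ and $\min v=-1$. For $u^0\in\mathcal N$,
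\begin{align}
\min_{\bar I}\,(1+u(t))&\sim\frac{2^{5/4}\,\Gamma(3/4)}{\pi}\,\sqrt{\lambda\e}\ (T-t)^{1/4}&&\text{as }t\to T\,,\label{rate}\\
1+u(T,x)&\sim\frac{2^{5/4}}{\sqrt\pi}\,\sqrt{\lambda\e}\ |x-a|^{1/2}&&\text{as }x\to a\,,\label{final}
\end{align}
and, weakly in the sense of measures on $\bar I$,
\begin{equation}\label{dirac}
\min_{\bar I}\,(1+u(t))\ \big(\e^2|\partial_x\psi|^2+|\partial_z\psi|^2\big)\big|_{z=u}\ \longrightarrow\ \frac{4\e}{\pi}\,\delta_a\qquad\text{as }t\to T\,.
\end{equation}
\end{thm}

No symmetry is assumed. By \eqref{needle}, the maximal slope is at least of order $(T-t)^{-1/4}$, so the two singularities allowed by \cite{ELW14} occur together.

Theorem~\ref{A} is proved in Section~\ref{Sec2}. Close to touchdown the tip of the membrane is much narrower than its distance to the plate. The potential is then that of a slit facing a plane, and the whole force acts at the lowest points (Proposition~\ref{slit}). Rescaled solutions therefore converge to solutions of a heat equation with a sink of strength proportional to the inverse of the minimum, carried by the set where the minimum is attained. This alone would allow the tip to drift or to split. We show that the horizontal balance of forces and the energy inequality also survive in the limit, and use them to prove a Liouville theorem (Proposition~\ref{liou}). A separate argument (Lemma~\ref{interior}) shows that the sharpening tip does not become singular before it reaches the plate.

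On a half-line, $U$ is the self-similar solution of the boundary quenching problem studied by Fila and Levine \cite{FL}. The similarity variables are those of Giga and Kohn \cite{GK}, and the plan of deducing stability from a Liouville theorem comes from the theory of semilinear heat equations \cite{FMZ, MZ98}. The energy structure of the free boundary model, and the use of an $L_1$-bound on the force to continue solutions, appear for the fourth-order problem in \cite{LW14, LW20}.

\medskip

Our second result concerns arbitrary initial values. It shows that the gap never closes faster than in \eqref{rate} at an interior touchdown, and that $1/2$ is the only cusp exponent compatible with the parabolic scaling.

\begin{thm}\label{B}
Let $\e>0$ and $\lambda>0$, and let $u$ be a maximal solution to \eqref{P1}-\eqref{P4} with $T<\infty$.
\begin{itemize}
\item[(i)] Let $J\subset I$ be a compact interval. If the infimum of $1+u$ is zero on $[0,T)\times J$ and positive on $[0,T)\times\partial J$, then there is $C>0$ such that
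$$\min_J\,(1+u(t))\le C\,(T-t)^{1/4}\,,\qquad t\in[0,T)\,.$$
\item[(ii)] If $a\in I$, $\beta\in(0,1)$, and
\begin{equation}\label{beta}
1+u(t,x)=\big(\sqrt{T-t}+|x-a|\big)^{\beta+o(1)}\qquad\text{as }(t,x)\to(T,a)\,,
\end{equation}
then $\beta=1/2$.
\end{itemize}
\end{thm}

The proof, given in Section~\ref{Sec3}, combines the bounds on the force with a comparison argument and a volume balance. The stable touchdown of \eqref{sar} corresponds to \eqref{beta} with $\beta=2/3$, so it occurs for no $\e>0$. This is consistent with the convergence results of \cite{ELW14, LW13}, since the needle \eqref{needle} is slender only once the gap is small compared with $\lambda\e^2$. We do not claim that every touchdown is a needle touchdown. In particular, we do not decide for which parameters the flat state $u^0=0$ belongs to $\mathcal N$.

\section{Stable needle touchdown: Proof of Theorem~\ref{A}}\label{Sec2}

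We first make the elliptic equation isotropic by setting
$$
y:=\e(1+z)\,,\qquad h:=\e(1+u)\,,\qquad \mu:=\lambda\e^3\,,\qquad \kappa:=\frac{4\mu}{\pi}\,.
$$
Let $\cS:=\{h\in W_q^2(I): h(\pm1)=\e,\ h>0\}$. For $h\in\cS$, let $\psi_h$ be the harmonic function in $\Omega_h:=\{x\in I,\ 0<y<h(x)\}$ with boundary values $y/h(x)$. It takes values in $[0,1]$, and we extend it by $1$ above the graph of $h$. With the trace taken from $\Omega_h$, we put
$$
g(h)(x):=|\nabla\psi_h(x,h(x))|^2\,,\qquad E(h):=\int_{\Omega_h}|\nabla\psi_h|^2\,.
$$
The problem then reads
\begin{equation}\label{h}
\partial_th-\partial_x^2h=-\mu\,g(h)\,,\qquad h(t,\pm1)=\e\,.
\end{equation}
Since $g\ge0$, a solution never exceeds the maximum of its initial value.

We use two facts from \cite[Prop.~2.1, Lem.~2.2, Lem.~2.3]{ELW14}. The first is stated there on a rectangle, after a change of variables which preserves $W_2^2$.
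\begin{itemize}
\item[(F1)] If $h\in\cS$ and $\phi\in W_2^1(\Omega_h)$ vanishes on $\partial\Omega_h$, then $\|\phi\|_{W_2^2}\le C\|\Delta\phi\|_{L_2}$. Also, $\|\psi_h\|_{W_2^2(\Omega_h)}\le C$. Here $C$ depends on $h$ only through bounds for $\|h\|_{W_q^2}$ and $1/\min h$.
\item[(F2)] The map $g$ is locally Lipschitz continuous from $\cS$ to $W_2^s(I)$ for $s<1/2$, hence to $W_q^\sigma(I)$ for $\sigma:=1/(2q)$. The Dirichlet heat semigroup maps $W_q^\sigma(I)$ to $W_q^2(I)$ with norm at most $Ct^{\sigma/2-1}$.
\end{itemize}
By (F2) and Gronwall's lemma, the maximal existence time is lower semicontinuous on $\cS$, and solutions depend continuously on their initial values on compact time intervals. In what follows $G_t$ is the heat kernel on $\R$, and constants may depend on $\e$, $\lambda$, and $q$.

\subsection{The force on a slender membrane}

We begin with the Rellich identities expressing the vertical and horizontal balance of forces.

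\begin{lem}\label{ident}
Let $h\in\cS$ and $\psi=\psi_h$. If $\eta$ is Lipschitz continuous on $\overline{\Omega_h}$ and vanishes for $y=0$ and for $x=\pm1$, and if $\chi\in C_c^\infty(I)$, then
\begin{align}
\int_I\eta(x,h(x))\,g(h)\,\rd x&=\int_{\Omega_h}\Big[2\,\partial_x\eta\,\partial_x\psi\,\partial_y\psi+\partial_y\eta\,\big(|\partial_y\psi|^2-|\partial_x\psi|^2\big)\Big]\,,\label{vert}\\
\int_I\chi\,g(h)\,\partial_xh\,\rd x&=\int_{\Omega_h}\chi'(x)\,\big(|\partial_y\psi|^2-|\partial_x\psi|^2\big)\,.\label{hor}
\end{align}
For $h_0,h_1\in\cS$ and $h_\theta:=(1-\theta)h_0+\theta h_1$,
\begin{equation}\label{dE}
E(h_1)-E(h_0)=-\int_0^1\int_Ig(h_\theta)\,(h_1-h_0)\,\rd x\,\rd\theta\,.
\end{equation}
Solutions to \eqref{h} satisfy
\begin{equation}\label{energy}
\int_{t_1}^{t_2}\|\partial_th\|_{L_2}^2\,\rd t+\Big[\tfrac12\|\partial_xh\|_{L_2}^2-\mu E(h)\Big]_{t_1}^{t_2}=0\,.
\end{equation}
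\end{lem}

\begin{proof}
The vector fields
$$
\big(2\partial_x\psi\,\partial_y\psi,\ |\partial_y\psi|^2-|\partial_x\psi|^2\big)\qquad\text{and}\qquad\big(|\partial_y\psi|^2-|\partial_x\psi|^2,\ -2\partial_x\psi\,\partial_y\psi\big)
$$
belong to $W_1^1(\Omega_h)$ and are divergence free. On the graph, $\partial_x\psi=-\partial_xh\,\partial_y\psi$, so their scalar products with $(-\partial_xh,1)$ are $g(h)$ and $g(h)\partial_xh$. The second field has no flux through $y=0$. Gauss' theorem gives \eqref{vert} and \eqref{hor}.

Let $k\in W_q^2(I)$ with $k(\pm1)=0$ and $\eta:=yk/h$. The map $(x,y)\mapsto(x,y+\theta\eta)$ takes $\Omega_h$ to $\Omega_{h+\theta k}$ and preserves the boundary values. Thus $E(h+\theta k)$ is the minimum, over a fixed affine subspace of $W_2^1(\Omega_h)$, of a coercive quadratic form depending smoothly on $\theta$. Its derivative at $\theta=0$ is the derivative of the form evaluated at $\psi$, which is minus the right-hand side of \eqref{vert}. It therefore equals $-\int_Ig(h)k$, and \eqref{dE} follows. By \eqref{dE} and (F2), $\frac{\rd}{\rd t}E(h)=-\int_Ig(h)\partial_th$ along solutions, whence \eqref{energy}.
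\end{proof}

The next bounds on the force do not depend on the slope of the membrane.

\begin{lem}\label{bounds}
Let $h\in\cS$, and let $B_r$ be a disc such that the concentric disc $B_{2r}$ lies in $I\times(0,\infty)$. Then, with absolute constants,
\begin{equation}\label{disc}
\int_{B_r}|\nabla\psi_h|^2\le C\,,\qquad \int_{\{x\,:\,(x,h(x))\in B_{r/2}\}}g(h)\,\rd x\le\frac Cr\int_{B_r}|\nabla\psi_h|^2\,.
\end{equation}
Let further $h\le K$, let $J\subset I$ be a compact interval, and let $b>0$. For each interval $J'\subset J$ of length at most $b$,
\begin{equation}\label{loc}
\int_{J'\cap\{h\ge b\}}g(h)\,\rd x\le\frac{C(J,K)}{b}\,.
\end{equation}
If $h(x)\ge c|x-a|^\beta$ on $J$ for some $a\in J$, $c>0$, and $\beta\in(0,1)$, then
\begin{equation}\label{tail}
\int_{J\cap\{h\ge b\}}g(h)\,\rd x\le\frac{C(J,K,c,\beta)}{b}\,.
\end{equation}
\end{lem}

\begin{proof}
As $1-\psi_h$ is harmonic where it does not vanish,
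\begin{equation}\label{cacc}
\int\eta\,|\nabla\psi_h|^2=\frac12\int(1-\psi_h)^2\,\Delta\eta\,,\qquad\eta\in C_c^\infty(I\times(0,\infty))\,.
\end{equation}
Cut-off functions in \eqref{cacc} and \eqref{vert} give \eqref{disc}. For $j\ge0$ with $2^jb\le K$, the rectangle $J'\times[2^jb,2^{j+1}b]$ is covered by a bounded number of discs $B_{r/2}$ as in \eqref{disc} with $r$ comparable to $2^jb$. Summation over $j$ gives \eqref{loc}. Under the last assumption, $J\cap\{2^jb\le h\le2^{j+1}b\}$ is covered by a bounded number of intervals of length $2^jb$. Applying \eqref{loc} to these and summing again gives \eqref{tail}.
\end{proof}

We now compute the force on a cusp close to the plate.

\begin{prop}\label{slit}
Let $J\subset I$ be a compact interval, let $(a_n)$ stay in a compact subset of its interior, and let $h_n\in\cS$ be uniformly bounded. Assume that $m_n:=\min_Jh_n\to0$ and that $h_n(x)\ge c|x-a_n|^\beta$ on $J$ for some $c>0$ and $\beta\in(0,1)$. Then, for each $\theta>0$,
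\begin{equation}\label{force}
m_n\int_Jg(h_n)\,\rd x\longrightarrow\frac4\pi\,,\qquad m_n\int_{J\cap\{h_n>(1+\theta)m_n\}}g(h_n)\,\rd x\longrightarrow0\,.
\end{equation}
Moreover, if $b_n/m_n\to0$ and $R>0$, then
\begin{equation}\label{thin}
\int_{\{|x-a_n|<b_n,\ 0<y<Rm_n\}}|\nabla\psi_{h_n}|^2\longrightarrow0\,.
\end{equation}
\end{prop}

\begin{proof}
Put $\Psi_n(X,Y):=\psi_{h_n}(a_n+m_nX,m_nY)$ for $a_n+m_nX\in J$. The rescaled region above the graph is contained in
$$
\{Y\ge1,\ |X|\le Cm_n^{1/\beta-1}Y^{1/\beta}\}\,,
$$
and it contains a half-line $L_n=\{X_n\}\times[1,\infty)$, where necessarily $X_n\to0$. The function $1-\Psi_n$ is subharmonic, at most $1$, and zero on $L_n$. Comparison with the harmonic measure of the circle in a disc slit along a radius gives $1-\Psi_n\le C\,\mathrm{dist}(\cdot,L_n)^{1/2}$ on bounded sets. Near $Y=0$ we can use odd reflection. Hence each limit of a subsequence of $(\Psi_n)$ is a bounded harmonic function in the upper half-plane minus $L:=\{0\}\times[1,\infty)$, with boundary values $0$ on $Y=0$ and $1$ on $L$. There is only one such function, namely
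$$
\Psi=\frac2\pi\,\mathrm{Im}\,\mathrm{arsinh}\,\zeta\,,\qquad\zeta=X+iY\,.
$$
The convergence is smooth off $L$, up to $Y=0$. Since \eqref{cacc} holds for $\Psi_n$ and for $\Psi$, the localized Dirichlet integrals converge. Thus $\nabla\Psi_n\to\nabla\Psi$ strongly in $L_2$ on bounded subsets of the half-plane, which implies \eqref{thin}.

Let $\omega_n$ be the image of the measure $m_ng(h_n)\mathbf 1_J\,\rd x$ under $x\mapsto(x-a_n,h_n(x))/m_n$. We have $(\partial_Y\Psi+i\partial_X\Psi)^2=4\pi^{-2}(1+\zeta^2)^{-1}$. For $\eta\in C_c^\infty(\R\times(0,\infty))$, the identity \eqref{vert} and the Cauchy--Pompeiu formula yield
$$
\int\eta\,\rd\omega_n\longrightarrow\frac4{\pi^2}\,\mathrm{Im}\int\frac{\partial_X\eta+i\partial_Y\eta}{1+\zeta^2}\,\rd(X,Y)=\frac4\pi\,\eta(0,1)\,.
$$
By \eqref{tail}, $\omega_n(\{Y\ge R\})\le C/R$, while the remaining part of $\omega_n$ lives on a bounded set. So no mass is lost, and \eqref{force} follows.
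\end{proof}

\subsection{Regularity where the gap is open}

A force bounded only in $L_1$ just fails to give a bound on the slope. It does, however, keep the membrane from forming an exact slit, and this is enough.

\begin{lem}\label{interior}
Let $J'\Subset J\Subset I$ be open intervals and $K\ge1$. Let $h$ solve \eqref{h} on $[t_0,t_1)$ with $t_1-t_0\le K$. Assume that $h\le K$, that $h\ge1/K$ on $[t_0,t_1)\times J$, and that $\|h(t_0)\|_{W_q^2(J)}\le K$. Then $\|h(t)\|_{W_q^2(J')}\le C(J,J',K)$ for $t\in[t_0,t_1)$.
\end{lem}

\begin{proof}
For a cut-off function $\chi\in C_c^\infty(J)$ put
$$
Z(t):=\mu\int_{t_0}^tG_{t-s}*\big(\chi g(h(s))\big)\,\rd s\,.
$$
By \eqref{loc}, $\chi g(h)$ is bounded in $L_1$, so $Z$ is bounded. On an interval where $\chi=1$, the sum $h+Z$ is a bounded solution of the heat equation with initial value $h(t_0)$, and is thus bounded in $W_q^2$ on smaller intervals. We improve the regularity of $Z$ in stages, each time shrinking the interval and the support of $\chi$.

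The second difference of $G_s$ with step $k$ is at most $C\min\{s^{-1/2},k^2s^{-3/2}\}$, and the first one is at most $C|k|^{1/2}s^{-3/4}$. Consequently,
\begin{equation}\label{zyg}
\begin{split}
|h(t,x+k)+h(t,x-k)-2h(t,x)|&\le C_1|k|\,,\\
|h(t,x+k)-h(t,x)|&\le C_1|k|^{1/2}\,.
\end{split}
\end{equation}
Fix $t$, and let $B_r$ be small discs centered at a point $(x,h(t,x))$. Define $\phi_0\in(0,\pi/2)$ by $\cot\phi_0=C_1$. By \eqref{zyg}, for each $\phi\in(0,\phi_0)$ at least one of the two points $(x\pm r\sin\phi,h(t,x)+r\cos\phi)$ lies above the graph. So each arc of $\partial B_r$ on which $w:=1-\psi_{h(t)}$ is positive has length at most $(2\pi-\phi_0)r$. Following Carleman's classical method, we apply Wirtinger's inequality on these arcs and find
$$
\int_{B_r}|\nabla w|^2=\int_{\partial B_r}w\,\partial_rw\le\frac{(2\pi-\phi_0)\,r}{2\pi}\int_{\partial B_r}|\nabla w|^2\,.
$$
Integrating this differential inequality and using \eqref{disc} gives $\int_{B_r}|\nabla w|^2\le Cr^{1+2\gamma}$, where $1+2\gamma:=2\pi/(2\pi-\phi_0)$. By \eqref{zyg}, the graph over $(x-k,x+k)$ lies in a disc of radius $Ck^{1/2}$. Hence \eqref{disc} gives
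$$
\int_{x-k}^{x+k}g(h(t))\le Ck^\gamma\,.
$$
It follows that $\|\partial_x^jG_s*(\chi g(h))\|_{L_\infty}\le Cs^{(\gamma-1-j)/2}$ for $j=1,2$, so that $Z(t)$ is bounded in $C^{1+\gamma}$. After decreasing $\gamma$ if necessary, the same holds locally for $h(t)$. The boundary estimate \cite[Cor.~8.36]{GT} for harmonic functions in $C^{1+\gamma}$-domains now bounds $\chi g(h)$ in $C^\gamma$. Therefore $\|\partial_x^2G_s*(\chi g(h))\|_{L_\infty}\le Cs^{\gamma/2-1}$, and $Z(t)$ is bounded in $W_\infty^2$.
\end{proof}

Near the fixed ends an estimate for short times will suffice. Given $a\in I$, we write $O_\ell:=\{x\in\bar I:|x-a|\ge\ell\}$, and we take $\ell>0$ so small that $[a-4\ell,a+4\ell]\subset I$.

\begin{lem}\label{ends}
Let $K\ge1$.
\begin{itemize}
\item[(i)] If $h\in\cS$ satisfies $h\ge1/K$ on $O_\ell$ and $\|h\|_{W_q^2(O_\ell)}\le K$, then, for $\ell'>\ell$, we have $\|g(h)\|_{W_q^\sigma(O_{\ell'})}\le C(a,\ell,\ell',K)$.
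\item[(ii)] There are $\tau_0>0$ and $C>0$, depending on $a$, $\ell$, and $K$, with the following property. Let $h\le K$ solve \eqref{h} on $[t_0,t_1)$ with $t_1-t_0\le\tau_0$. If $h\ge1/K$ on $[t_0,t_1)\times O_\ell$ and $\|h(t_0)\|_{W_q^2(O_\ell)}\le K$, then $\|h(t)\|_{W_q^2(O_{2\ell})}\le C$ on $[t_0,t_1)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Extend $h|_{O_\ell}$ to $\tilde h\in\cS$ with $\|\tilde h\|_{W_q^2}+1/\min\tilde h\le C$. Over $O_\ell$, the function $\phi:=\psi_h-\psi_{\tilde h}$ is harmonic, bounded by $1$, and zero on $\partial\Omega_{\tilde h}$. Let $\chi=\chi(x)$ be a cut-off function supported in $O_\ell$ and equal to $1$ on $O_{\ell'}$. We choose its support at a positive distance from $a\pm\ell$, so that Caccioppoli's inequality bounds $\Delta(\chi\phi)$ in $L_2(\Omega_{\tilde h})$. By (F1), $\psi_h$ is bounded in $W_2^2$ over $O_{\ell'}$. The trace of its gradient is then bounded in $W_2^{1/2}$, and the square of this trace in $W_2^s$ for all $s<1/2$, hence in $W_q^\sigma$.

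(ii) Lemma~\ref{interior} bounds $h$ in $W_q^2$ on $\{3\ell/2\le|x-a|\le4\ell\}$. Let $\chi$ be supported in $O_{2\ell}$ and equal to $1$ on $O_{3\ell}$. Then $v:=\chi(h-\e)$ vanishes at $\pm1$ and solves
$$
\partial_tv-\partial_x^2v=-\mu\chi g(h)-2\chi'\partial_xh-\chi''(h-\e)\,.
$$
By (i), applied on $O_{3\ell/2}$, the norm of the right-hand side in $W_q^\sigma(I)$ is at most $P(\|v\|_{W_q^2})$ for a nondecreasing function $P$ depending on $a,\ell,K$. By (F2),
$$
\|v(t)\|_{W_q^2}\le C+C(t-t_0)^{\sigma/2}\,P\Big(\sup_{[t_0,t]}\|v\|_{W_q^2}\Big)\,,
$$
and a continuity argument concludes the proof.
\end{proof}

\subsection{A Liouville theorem for the limit problem}

Let $H$ be a positive continuous function on $(-\infty,\hat t\,)\times\R$ which tends to $\infty$ as $|x|\to\infty$, locally uniformly in $t$. Assume that $\partial_tH\in L_{2,\mathrm{loc}}$ and that $t\mapsto\partial_xH(t)$ is continuous with values in $L_{2,\mathrm{loc}}(\R)$. Put $M(t):=\min H(t)$. We say that $H$ solves the \emph{point force problem} if the following three conditions hold.
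\begin{itemize}
\item[(L1)] For a.e. $t$, $\partial_tH-\partial_x^2H=-\nu_t$, where $\nu_t$ is a nonnegative measure of mass $F(t):=\kappa/M(t)$ carried by the set of minimum points of $H(t)$.
\item[(L2)] For a.e. $t$, $\partial_x\big(|\partial_xH|^2\big)=2\,\partial_tH\,\partial_xH$.
\item[(L3)] If $t_1<t_2<\hat t$ and $\chi\in C_c^\infty(\R)$ equals $1$ near all minimum points of $H(t)$, $t\in[t_1,t_2]$, then
$$
\int_{t_1}^{t_2}\!\!\int_\R\big(\chi|\partial_tH|^2+\chi'\partial_xH\,\partial_tH\big)+\big[\cE_\chi(H)\big]_{t_1}^{t_2}\le0\,,
$$
where $\cE_\chi(H):=\frac12\int_\R\chi|\partial_xH|^2+\kappa\log M$.
\end{itemize}
These conditions are invariant under translations and under $H\mapsto r^{-1/2}H(r^2t,rx)$.

The function $\bH:=\sqrt\mu\,U$ is invariant under this scaling and strictly increasing in $|x|$. It satisfies $\partial_t\bH-\partial_x^2\bH=-\bF\delta_0$ with $\bF(t):=2\partial_x\bH(t,0^+)$. Writing $A:=2^{1/4}\sqrt\mu/\pi$ and $\bM(t):=\bH(t,0)$, we compute from \eqref{U} that
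\begin{equation}\label{expl}
\bM=2A\,\Gamma(\tfrac34)\,|t|^{1/4}\,,\qquad\bF=A\,\Gamma(\tfrac14)\,|t|^{-1/4}\,,\qquad\bH(0,x)=2A\sqrt{\pi|x|}\,.
\end{equation}
Since $\Gamma(1/4)\Gamma(3/4)=\pi\sqrt2$, we have $\bF\bM=\kappa$. Thus $\bH$ solves the point force problem, with equality in (L3). Furthermore, $\bH$ is comparable to $(\sqrt{|t|}+|x|)^{1/2}$, and the bounds $|\partial_x\bH|\le C|t|^{-1/4}$ and $|\partial_t\bH|\le C|t|^{-3/4}$ give
\begin{equation}\label{shift}
\Big|\frac{\bH(t-\tau,x-\alpha)}{\bH(t,x)}-1\Big|\le C\Big(\frac{|\tau|}{|t|}+\frac{|\alpha|}{\sqrt{|t|}}\Big)\,,\qquad|\tau|\le\frac{|t|}2\,.
\end{equation}

\begin{prop}\label{liou}
There is $\delta_*\in(0,1/2)$ such that, for $\hat t\le0$, each solution to the point force problem with $|H/\bH-1|\le\delta_*$ on $(-\infty,\hat t\,)\times\R$ is of the form $H(t,x)=\bH(t-\tau,x-\alpha)$.
\end{prop}

By restriction and scaling it suffices to treat a solution on $(-\infty,-1]\times\R$. We use the variables $s=-\log|t|\le0$ and $\xi=x/\sqrt{|t|}$, and set
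$$
W(s,\xi):=|t|^{-1/4}H(t,x)\,,\qquad\Phi:=\bH(-1,\cdot)\,,\qquad V:=W-\Phi\,,\qquad p:=\Phi'(0^+)\,.
$$
Derivatives of $\Phi$ are taken on $\R\setminus\{0\}$, where $\mathcal A\Phi=0$ for $\mathcal A:=\partial_\xi^2-\frac\xi2\partial_\xi+\frac14$. The even function $\varphi_0:=-\Phi''=\frac14\Phi-\frac\xi2\Phi'$ and the odd function $\varphi_1:=\Phi'$ satisfy
\begin{equation}\label{eig}
\mathcal A\varphi_j=2^{-j}\varphi_j\,,\quad\varphi_j'(0^+)=-\gamma_j\varphi_j(0^+)\,,\qquad\gamma_0:=\frac p{\Phi(0)}\,,\quad\gamma_1:=-\frac{\Phi''(0)}p\,,
\end{equation}
as one sees by differentiating $\mathcal A\Phi=0$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L_2(\R,\rho\,\rd\xi)$ with $\rho:=e^{-\xi^2/4}$.

We may assume that
\begin{equation}\label{orth}
\langle V(0,\cdot),\varphi_0\rangle=\langle V(0,\cdot),\varphi_1\rangle=0\,.
\end{equation}
Indeed, replace $H$ by $(1+\tau)^{-1/4}H(\tau+(1+\tau)t,\alpha+\sqrt{1+\tau}\,x)$. The new $V(0,\cdot)$ depends continuously on $(\tau,\alpha)$ and equals $-\tau\varphi_0+\alpha\varphi_1+o(|\tau|+|\alpha|)+O(\delta_*)$ in the norm $\|\cdot\|$. Brouwer's theorem provides $(\tau,\alpha)=O(\delta_*)$ for which \eqref{orth} holds. By \eqref{shift} we then still have $|V|\le C\delta_*\Phi$. We introduce
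$$
N:=\sup_{s\le0}\|V(s)\|\,,\qquad N_\infty:=\sup_{s\le0}\|V(s)\|_{L_\infty(-1,1)}\,,\qquad\Theta:=N+N_\infty\le C\delta_*\,,
$$
and assume for contradiction that $\Theta>0$. The constants in the next three lemmas do not depend on $H$ or on $\delta_*$, provided the latter is small.

Since $p>0$, all minimum points of $W(s)$ lie in $(-b,b)$, where $b:=C_0\Theta\le1/5$ for a suitable constant $C_0$. Put $\Lambda(s,\xi):=|t|^{3/4}\partial_tH(t,x)$ and
$$
D(s):=\|\Lambda(s)-\Phi''\|_{L_2(-1,1)}\,,\qquad d(s):=\Theta^2+\Theta^{1/2}D(s)\,.
$$
We first show that the tip acts on the rest of the membrane through linear transmission conditions, up to an error of size $d$. Primes denote $\xi$-derivatives.

\begin{lem}\label{tip}
For a.e. $s\le0$,
\begin{align}
V'(b)-V'(-b)&=-\gamma_0\big(V(b)+V(-b)\big)+O(d)\,,\label{t1}\\
V'(b)+V'(-b)&=-\gamma_1\big(V(b)-V(-b)\big)+O(d)\,,\label{t2}\\
\int_{-b}^b|\partial_sV|\,\rd\xi&=O(d)\,,\label{t3}\\
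W(0)-\min W&=\frac12\int|\xi|\,\rd\nu+O(\Theta^2+\Theta D)\,,\label{t4}
\end{align}
where $\nu:=W''-\Lambda$ and the argument $s$ is omitted.
\end{lem}

\begin{proof}
Let $m:=\min W=\Phi(0)+O(\Theta)$. As $\kappa=2p\Phi(0)$, the mass of $\nu$ is
$$
f:=\frac\kappa m=2p-2\gamma_0\big(m-\Phi(0)\big)+O(\Theta^2)\,.
$$
We have $\int_{-b}^b|\Lambda-\Phi''|\le C\Theta^{1/2}D$, and thus $\omega:=\int_{-b}^b|\Lambda|\le C(\Theta+\Theta^{1/2}D)$. By (L1), $W'$ has locally bounded variation and only upward jumps. By (L2), $|W'|$ has an absolutely continuous representative whose derivative is bounded in modulus by $|\Lambda|$.

Suppose first that $\nu=f\delta_{\xi_0}$. The one-sided limits of $W'$ at $\xi_0$ have the same modulus and differ by $f$, so they are $\pm f/2$. Therefore
$$
W'(\xi)=\frac f2\,\mathrm{sign}(\xi-\xi_0)+\int_{\xi_0}^\xi\Lambda\,,\qquad W(\xi)=m+\frac f2|\xi-\xi_0|+O(\Theta\omega)\,,\qquad|\xi|\le b\,.
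$$
This gives \eqref{t4} and
$$
V(\pm b)=m-\Phi(0)\mp p\xi_0+O(d)\,,\qquad V'(\pm b)=\pm\Big(\frac f2-p\Big)-\xi_0\Phi''(0)+O(d)\,,
$$
from which \eqref{t1} and \eqref{t2} follow.

Suppose next that the support of $\nu$ contains two points. Both are minimum points, so $W$ has a local maximum between them. As $W'$ cannot jump downward, it vanishes there. Hence $|W'|\le\omega$ on $[-b,b]$ and $f\le3\omega$. So $\omega$ is bounded below by a positive constant, and $1+\omega\le Cd$ because $\Theta$ is small. All terms in \eqref{t1} and \eqref{t2} are then $O(d)$, and the two main terms in \eqref{t4} are $O(\Theta)=O(\Theta\omega)$.

In both cases $|V'|\le C(1+\omega)$ on $(-b,b)$, and \eqref{t3} follows from $\partial_sV=\Lambda-\Phi''-\frac\xi2V'+\frac14V$.
\end{proof}

The size of $D$ is controlled by the energy inequality.

\begin{lem}\label{rel}
We have
\begin{equation}\label{Dest}
\sup_{s\le0}\int_{s-1}^sD^2\le C\Theta^2\,,\qquad N_\infty^2\le C\big(N\Theta+\Theta^3\big)\,.
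\end{equation}
\end{lem}

\begin{proof}
By scaling it suffices to estimate $\int_{-1}^0D^2$ and $\|V(0,\cdot)\|_{L_\infty(-1,1)}$. We return to the variables $(t,x)$ with $t\in[-4,-1]$. Put $Z:=H-\bH$, so that
\begin{equation}\label{Z}
\partial_tZ=\partial_x^2Z-\nu_t+\bF\delta_0\,.
\end{equation}
By interior estimates for the heat equation, $Z$ and its derivatives are $O(N)$ for $1\le|x|\le3$. In particular, $Z=O(\Theta)$ for $|x|\le3$. Choose $\chi\in C_c^\infty(-3,3)$ with $0\le\chi\le1$ and $\chi=1$ on $[-2,2]$, and define
$$
\cD^2:=\int\chi|\partial_tZ|^2\,,\qquad\cR:=\frac12\int\chi|\partial_xZ|^2+\kappa\log\frac M\bM-\bF Z(t,0)\,.
$$
Then $D\le C\cD$. With $X(t):=H(t,0)-M(t)\ge0$ we have $Z(t,0)=M-\bM+X$, and so
\begin{equation}\label{R1}
\cR=\frac12\int\chi|\partial_xZ|^2-\bF X+O(\Theta^2)\,.
\end{equation}

Let $w:=\partial_t\bH$. An integration by parts shows that
$$
\cR=\cE_\chi(H)-\cE_\chi(\bH)+\int(\chi w+\chi'\partial_x\bH)Z\,.
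$$
From (L3) for $H$ and the corresponding equality for $\bH$ we get, in the sense of distributions,
$$
\frac{\rd\cR}{\rd t}+\cD^2\le-\int\chi'\partial_xZ\,\partial_tZ-\int w\,(\chi\partial_tZ+\chi'\partial_xZ)+\int(\chi\partial_tw+\chi'\partial_xw)Z\,.
$$
The first integral is $O(\Theta^2)$. We test \eqref{Z} with $\chi w$ and use $\partial_x^2w=\partial_tw+\bF'\delta_0$ to see that the last two terms add up to
$$
\int w\,\rd\nu_t-\bF\bM'-\bF'Z(t,0)\,.
$$
Since $w=\bM'+\frac12\bF'|x|+O(x^2)$, this equals
$$
\Big[(F-\bF)\bM'-\bF'(M-\bM)\Big]+\bF'\Big[\frac12\int|x|\,\rd\nu_t-X\Big]+O(\Theta^2)\,.
$$
The first bracket is $O(\Theta^2)$ because $FM=\bF\bM=\kappa$, and the second is estimated by \eqref{t4}. Thus
\begin{equation}\label{R2}
\frac{\rd\cR}{\rd t}+\cD^2\le C(\Theta^2+\Theta\cD)\,.
\end{equation}

Next we test \eqref{Z} with $\chi Z$. On the support of $\nu_t$ we have $Z=M-\bM-\frac12\bF|x|+O(\Theta^2)$. Using \eqref{t4} once more,
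$$
\int\chi|\partial_xZ|^2=\bF Z(t,0)-\int Z\,\rd\nu_t+O(\Theta^2+\Theta\cD)=2\bF X+O(\Theta^2+\Theta\cD)\,.
$$
By \eqref{R1}, $|\cR|\le C(\Theta^2+\Theta\cD)$ for a.e. $t$. We multiply \eqref{R2} by $\zeta^2$, where $\zeta(t):=\min\{t+4,1\}$, and integrate over $(-4,-1)$. With the bound on $|\cR|$ and Young's inequality we obtain
\begin{equation}\label{R3}
\cR(-1)+\frac12\int_{-3}^{-1}\cD^2\,\rd t\le C\Theta^2\,.
\end{equation}

It remains to bound $\cR(-1)$ from below. Let $t=-1$, let $x_0$ be a minimum point of $H(-1)$, and let $I_0$ be the open interval between $0$ and $x_0$. Put $Y:=\Phi(x_0)-\Phi(0)=p|x_0|+O(x_0^2)$, so that $Z(0)-Z(x_0)=X+Y$. If $x_0\ne0$, then
$$
\frac12\int_{I_0}|\partial_xZ|^2\ge\frac{(X+Y)^2}{2|x_0|}\ge\frac{2XY}{|x_0|}\ge\bF X-C\Theta^2\,,
$$
while $X=0$ if $x_0=0$. Together with \eqref{R1} and \eqref{R3} this yields
$$
\int_{-3}^{-1}\cD^2\,\rd t+\int_{(-1,1)\setminus I_0}|\partial_xZ|^2\le C\Theta^2\,,\qquad\int_{I_0}|\partial_xZ|^2\le C(X+\Theta^2)\,.
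$$
The first estimate in \eqref{Dest} is proved. By interpolation, $Z^2\le CN\Theta$ on the two intervals forming $(-1,1)\setminus I_0$. Hence $(X+|x_0|)^2\le C(X+Y)^2\le CN\Theta$. Finally, on $I_0$,
$$
|Z-Z(0)|^2\le C|x_0|(X+\Theta^2)\le C(N\Theta+\Theta^3)\,.\qedhere
$$
\end{proof}

The only growing modes of the linearized problem are $\varphi_0$ and $\varphi_1$, and they have been removed by \eqref{orth}. This leads to a superlinear bound on $N$.

\begin{lem}\label{gap}
We have $N^2\le C\Theta^{5/2}$.
\end{lem}

\begin{proof}
For functions $v,\phi$ in the $\rho$-weighted space $W_2^1(\R\setminus\{0\})$, with traces $v_\pm,\phi_\pm$ at $0^\pm$, let
\begin{align*}
Q(v,\phi):=\int_{\R\setminus\{0\}}\Big(\frac{v\phi}4-v'\phi'\Big)\rho\,\rd\xi&+\frac{\gamma_0}2(v_++v_-)(\phi_++\phi_-)\\
&+\frac{\gamma_1}2(v_+-v_-)(\phi_+-\phi_-)\,.
\end{align*}
By \eqref{eig}, $Q(v,\varphi_j)=2^{-j}\langle v,\varphi_j\rangle$. If $v_\pm=0$, the Gaussian Poincar\'e inequality, applied to the odd extension from each half-line, gives $Q(v,v)\le-\frac14\|v\|^2$. If instead $v$ is orthogonal to $\varphi_0$ and $\varphi_1$, choose $\varphi$ in their span with $\varphi_\pm=v_\pm$. Then
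$$
Q(v,v)\le Q(v,v)+Q(\varphi,\varphi)=Q(v-\varphi,v-\varphi)\le-\tfrac14\|v-\varphi\|^2\le-\tfrac14\|v\|^2\,.
$$
Consequently, for all $v$,
\begin{equation}\label{coer}
Q(v,v)\le-\tfrac14\|v\|^2+C\big(\langle v,\varphi_0\rangle^2+\langle v,\varphi_1\rangle^2\big)\,.
\end{equation}

Let $\tilde V$ be equal to $V$ for $|\xi|\ge b$ and to $V(s,\pm b)$ for $0<\pm\xi<b$. For $|\xi|\ge b$ we have $\partial_sV=\mathcal AV$, and the derivatives of $V$ grow at most polynomially. We integrate by parts on this set, insert \eqref{t1} and \eqref{t2} into the boundary terms, and use \eqref{t3} on $(-b,b)$. Since $b$ and $\|V\|_{L_\infty(-b,b)}$ are $O(\Theta)$, the result is
$$
\langle\partial_sV,\varphi_j\rangle=Q(\tilde V,\varphi_j)+O(d)\,,\qquad\langle\partial_sV,V\rangle=Q(\tilde V,\tilde V)+O(\Theta d)\,.
$$
Put $c_j:=\langle V,\varphi_j\rangle$. As $\langle\tilde V,\varphi_j\rangle=c_j+O(\Theta^2)$ and $\|\tilde V\|^2=\|V\|^2+O(\Theta^3)$, we infer from \eqref{coer} that
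$$
\frac{\rd c_j}{\rd s}=2^{-j}c_j+O(d)\,,\qquad\frac{\rd}{\rd s}\|V\|^2\le-\frac12\|V\|^2+C\big(c_0^2+c_1^2+\Theta d\big)\,.
$$
By Lemma~\ref{rel}, $\int_{s-1}^sd\le C\Theta^{3/2}$ for all $s\le0$. Integrating the first relation backward from $c_j(0)=0$ gives $|c_j|\le C\Theta^{3/2}$. Integrating the second one forward from $s=-\infty$, where $\|V\|$ stays bounded, gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{liou}]
Lemmas~\ref{rel} and~\ref{gap} imply $\Theta^2\le C\Theta^{9/4}$. For small $\delta_*$ this contradicts $0<\Theta\le C\delta_*$. Hence $V=0$.
\end{proof}

\subsection{Persistence of the needle}

Stability and existence will be obtained from the same argument. We shift time so that the reference singularity occurs at $(0,a)$, and consider a function $h_\infty$ on $[t_0,0]\times\bar I$ and functions $h_n$ on $[t_0,T_n)\times\bar I$ of one of the following two kinds.
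\begin{itemize}
\item[(A)] $h_\infty$ is a solution to \eqref{h} with a needle touchdown at $(0,a)$, and the $h_n$ are maximal solutions with $h_n(t_0)\to h_\infty(t_0)$ in $W_q^2(I)$.
\item[(B)] $h_\infty(t,x)=\vartheta(x)\bH(t,x-a)+(1-\vartheta(x))h_*(x)$, where $h_*\in\cS$ is smooth on $\bar I$ and $\vartheta\in C_c^\infty(I)$ takes values in $[0,1]$ and equals $1$ near $a$. For $t\le-1/n$, $h_n$ is given by the same formula with $\bH(t)$ replaced by $\varrho_n*\bH(t)$, where $\varrho_n$ is a mollifier supported in $[-1/n,1/n]$. For $t\ge-1/n$, $h_n$ is the maximal solution to \eqref{h} starting from $h_n(-1/n)\in\cS$.
\end{itemize}

\begin{prop}\label{persist}
In both cases, $h_n$ has a needle touchdown for all large $n$.
\end{prop}

In both cases $\liminf T_n\ge0$, and $h_n\to h_\infty$ uniformly on $[t_0,t]\times\bar I$ for each $t<0$. Let $\delta>0$ be a small multiple of $\delta_*$. We move $t_0$ closer to $0$ and choose $\ell>0$ and $c_*>0$ such that $J:=[a-4\ell,a+4\ell]\subset I$ and
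\begin{equation}\label{ref}
\Big|\frac{h_\infty(s,x)}{\bH(s,x-a)}-1\Big|\le\frac\delta4\ \text{ on }[t_0,0)\times J\,,\qquad h_\infty\ge3c_*\ \text{ on }[t_0,0]\times O_\ell\,.
\end{equation}
We call $t\in[t_0,T_n)$ \emph{controlled} if there are $\tau>t$ and $\alpha\in\R$ such that
\begin{equation}\label{ctrl}
\Big|\frac{h_n(s,x)}{\bH(s-\tau,x-\alpha)}-1\Big|<\delta\ \text{ on }[t_0,t]\times J\,,\qquad h_n>c_*\ \text{ on }[t_0,t]\times O_\ell\,.
\end{equation}
The controlled times form an interval $[t_0,T_n^*)$. Each fixed $t<0$ is controlled for large $n$, with $(\tau,\alpha)=(0,a)$. In case (B) the same is true of $t=-1/n$, since the mollification causes a relative error $O(n^{-1/2})$.

If $t_n$ are controlled times with parameters $(\tau_n,\alpha_n)$ and $\liminf t_n\ge0$, then
$$
\limsup_{n\to\infty}\bH(s-\tau_n,a-\alpha_n)\le2h_\infty(s,a)\,,\qquad s\in[t_0,0)\,.
$$
Letting $s\to0$ shows that
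\begin{equation}\label{par}
(t_n,\tau_n,\alpha_n)\longrightarrow(0,0,a)\,.
\end{equation}
In particular, $T_n^*\to0$. We put $s_n:=T_n^*-1/n$ in case (A) and $s_n:=-1/n$ in case (B). For $t\in[s_n,T_n^*)$ we read off new parameters from the solution: $\alpha_n(t)$ is a minimum point of $h_n(t)$, and $\tau_n(t)>t$ is defined by
\begin{equation}\label{canon}
\bM(t-\tau_n(t))=\min h_n(t)\,.
\end{equation}
Finally, we extend $h_n$ by $\e$ outside $I$ and define the measure $f_n(s):=(\partial_x^2h_n-\partial_th_n)(s)$ on $\R$.

\begin{lem}\label{unif}
There are $n_0$ and $C$ such that, for $n\ge n_0$, $t\in[s_n,T_n^*)$, and $s,s'\in[t_0,t]$,
\begin{gather}
\Big|\frac{h_n(s,x)}{\bH(s-\tau_n(t),x-\alpha_n(t))}-1\Big|\le\delta_*\,,\qquad x\in J\,,\label{u1}\\
\|h_n(s)\|_{W_q^2(O_{2\ell})}\le C\,,\qquad|f_n(s)|(\R)\le C(\tau_n(t)-s)^{-1/4}\,,\label{u2}\\
|h_n(s,x)-h_n(s',x')|\le C\big(|s-s'|^{1/4}+|x-x'|^{1/2}\big)\,,\qquad x,x'\in\R\,.\label{u3}
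\end{gather}
Moreover, $(\tau_n(t),\alpha_n(t))\to(0,a)$ as $n\to\infty$, uniformly in $t$.
\end{lem}

\begin{proof}
Let $(\tau,\alpha)$ be as in \eqref{ctrl}. By \eqref{par}, the minimum of $h_n(t)$ is attained in $J$ for large $n$. Then \eqref{ctrl} implies $|\tau_n(t)-\tau|\le C\delta(\tau-t)$ and $|\alpha_n(t)-\alpha|\le C\delta\sqrt{\tau-t}$, with $C$ depending only on $\bH$. This gives the last assertion and, by \eqref{shift} and the choice of $\delta$, also \eqref{u1}.

The first bound in \eqref{u2} follows from Lemma~\ref{ends}(ii), since $T_n^*\to0$. In case (A) we start at a fixed time in $(-\tau_0,0)$ and use continuous dependence before it. In case (B) we start at $-1/n$. This bound controls the Dirac masses of $f_n(s)$ at $\pm1$ and, by Lemma~\ref{ends}(i), the force outside $J$. Hence, up to a measure of uniformly bounded variation, $f_n(s)$ equals $\mu g(h_n(s))\mathbf 1_J$, or $\bF(s)\varrho_n(\cdot-a)$ if $s<-1/n$ in case (B). The first of these is estimated by \eqref{tail} and \eqref{u1}. For the second, note that $(\tau_n(t)-s)^{1/4}\le Ch_n(s,a)\le C|s|^{1/4}$. This proves \eqref{u2}.

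In Duhamel's formula
\begin{equation}\label{duh}
h_n(s)=G_{s-t_0}*h_n(t_0)-\int_0^{s-t_0}G_r*f_n(s-r)\,\rd r
\end{equation}
the functions $h_n(t_0)$ are uniformly Lipschitz continuous, and $|f_n(s-r)|(\R)\le Cr^{-1/4}$. Thus \eqref{u3} follows from
\begin{align*}
\int_0^\infty\min\{r^{-1/2},kr^{-1}\}\,r^{-1/4}\,\rd r&=Ck^{1/2}\,,\\
\int_0^\infty\min\{r^{-1/2},kr^{-3/2}\}\,r^{-1/4}\,\rd r&=Ck^{1/4}\,.\qedhere
\end{align*}
\end{proof}

We increase $n_0$ so that $s_n>t_0/2$ and $|\alpha_n(t)-a|\le\ell$ for $n\ge n_0$. On small scales the estimate \eqref{u1} now improves itself.

\begin{lem}\label{blow}
Let $n_k\ge n_0$ and $t_k\in[s_{n_k},T_{n_k}^*)$, and write $(\tau_k,\alpha_k):=(\tau_{n_k}(t_k),\alpha_{n_k}(t_k))$. Let $r_k\to0$ with $r_k^2\ge\tau_k-t_k$, and set
$$
H_k(t,x):=r_k^{-1/2}\,h_{n_k}(\tau_k+r_k^2t,\alpha_k+r_kx)\,,\qquad t\le\hat t_k:=\frac{t_k-\tau_k}{r_k^2}\,.
$$
Then, for each $R>1$, the supremum of $|H_k-\bH|$ over $[-R,\hat t_k]\times[-R,R]$ tends to zero.
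\end{lem}

\begin{proof}
It suffices to find a subsequence with this property. By \eqref{u1} and \eqref{u3} we may assume that $\hat t_k\to\hat t\in[-1,0]$ and that $H_k(\min\{t,\hat t_k\},x)$ converges locally uniformly to a function $H$, which satisfies $|H/\bH-1|\le\delta_*$ for $t<\hat t$. We claim that $H$ solves the point force problem on $(-\infty,\hat t\,)$.

\emph{Step 1: the force.} The measures $\nu_k(t):=(\partial_x^2H_k-\partial_tH_k)(t)$ are the images of $r_k^{1/2}f_{n_k}$ under the rescaling. By \eqref{u2},
\begin{equation}\label{nuk}
|\nu_k(t)|(\R)\le C|t|^{-1/4}\,.
\end{equation}
Let $\check t\in[-\infty,\hat t\,]$ be the limit, along a subsequence, of the rescaled time from which $h_{n_k}$ solves \eqref{h}. If $\check t$ is finite, we are in case (B), and
$$
\bH(-1/n_k,\alpha_k-a)\le Ch_{n_k}(-1/n_k,\alpha_k)\le Cr_k^{1/2}\,.
$$
Hence $1/n_k+|\tau_k|+|\alpha_k-a|^2\le Cr_k^2$. The mollification length is thus $o(r_k)$. So, for $t<\check t$, the limit $H$ is a translate of $\bH$, and $\nu_k(t)$ concentrates at its minimum point.

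For $t\in(\check t,\hat t\,)$, Proposition~\ref{slit} applies with $\beta=1/2$ by \eqref{u1}. It shows that $\nu_k(t)$ is nonnegative up to a vanishing error, that its mass tends to $\kappa/M(t)$, and that its variation outside any neighborhood of the minimum points of $H(t)$ tends to zero. By \eqref{nuk} and dominated convergence, $\partial_x^2H-\partial_tH=\nu_t\,\rd t$ with $\nu_t$ as in (L1).

\emph{Step 2: the slope.} We differentiate and rescale \eqref{duh}. For bounded $t$, the contribution of $h_{n_k}(t_0)$ to $\partial_xH_k$ is $O(r_k^{1/4})$ in $L_4(\R)$, and its time derivative tends to zero in $L_{4/3}(\R)\cap L_4(\R)$. The other contribution is
$$
-\int_{s<t}\partial_xG_{t-s}*\nu_k(s)\,\rd s\,.
$$
Since $\|\partial_xG_r\|_{L_4}=Cr^{-7/8}$, the bound \eqref{nuk} shows that the parts $s<-R$ and $s>t-1/R$ are uniformly small in $L_4(\R)$ for large $R$. By Step~1, in the remaining part we may restrict $\nu_k(s)$ to a fixed bounded interval, with a vanishing error. What is left stays in a compact subset of $L_4(\R)$. Therefore
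\begin{equation}\label{L4}
\partial_xH_k(t)\longrightarrow\partial_xH(t)\quad\text{in }L_4(\R)\,,\qquad t<\hat t\,,
\end{equation}
with locally uniform bounds. For $j\in\{4/3,4\}$ and $t'<t''$ in a compact subset of $(-\infty,\hat t\,)$, the same formula gives
\begin{equation}\label{L43}
\|\partial_xH_k(t'')-\partial_xH_k(t')\|_{L_j(\R)}\le C(t''-t')^{1/(2j)}\,,
\end{equation}
because $\|\partial_xG_r\|_{L_j}+r\|\partial_r\partial_xG_r\|_{L_j}=Cr^{-1+1/(2j)}$. In particular, $\partial_xH$ is continuous in $t$ with values in $L_4(\R)$. It therefore suffices to verify the remaining conditions on $(\check t,\hat t\,)$.

\emph{Step 3: the energy.} Let $\check t<t'<t''<\hat t$, and consider \eqref{energy} between the corresponding original times. Its first two terms are invariant under the rescaling. By \eqref{L4} and \eqref{L43} with $j=4/3$,
$$
\int_\R\big(|\partial_xH_k(t'')|^2-|\partial_xH_k(t')|^2\big)\longrightarrow\int_\R\big(|\partial_xH(t'')|^2-|\partial_xH(t')|^2\big)\,,
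$$
and the last integrand belongs to $L_1(\R)$.

For the increment of $-\mu E$ we use \eqref{dE}. Let $H^\theta:=(1-\theta)H(t')+\theta H(t'')$ and $M^\theta:=\min H^\theta$. The function $\theta\mapsto M^\theta$ is concave and Lipschitz continuous. Where it is differentiable, $H(t'')-H(t')=\partial_\theta M^\theta$ at all minimum points of $H^\theta$. The convex combinations of the two states of $h_{n_k}$ satisfy the assumptions of \eqref{tail}, Proposition~\ref{slit}, and Lemma~\ref{ends}(i). So their rescaled forces have uniformly bounded masses, which tend to $\kappa/M^\theta$, and they concentrate on the minimum points of $H^\theta$. Also, $H_k(t'')-H_k(t')$ is uniformly bounded on $\R$ by \eqref{u3}. Hence the increment of $-\mu E$ tends to
$$
\int_0^1\frac{\kappa}{M^\theta}\,\partial_\theta M^\theta\,\rd\theta=\kappa\log\frac{M(t'')}{M(t')}\,.
$$
We conclude that $\partial_tH_k$ is bounded in $L_2((t',t'')\times\R)$ and that
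\begin{equation}\label{glob}
\int_{t'}^{t''}\!\!\int_\R|\partial_tH|^2+\frac12\int_\R\big(|\partial_xH(t'')|^2-|\partial_xH(t')|^2\big)+\kappa\log\frac{M(t'')}{M(t')}\le0\,.
\end{equation}
By \eqref{L43} this extends to $t'=\check t$ if $\check t$ is finite. Let $\chi$ be as in (L3), and let $\chi_R$ be a standard cut-off function at a large radius $R$. On the support of $\chi_R-\chi$ the function $H$ solves the heat equation. We multiply this equation by $(\chi_R-\chi)\partial_tH$ and subtract the resulting identity from \eqref{glob}. Since $\|\chi_R'\|_{L_4}\to0$, letting $R\to\infty$ gives (L3).

\emph{Step 4: the horizontal balance.} For $\chi\in C_c^\infty((\check t,\hat t\,)\times\R)$,
$$
\iint\Big(\chi\,\partial_tH_k\,\partial_xH_k+\frac12\partial_x\chi\,|\partial_xH_k|^2\Big)=-\int\Big(\int_\R\chi\,\partial_xH_k\,\rd\nu_k(t)\Big)\rd t\,.
$$
By \eqref{hor}, the inner integral on the right is bounded by a constant times the Dirichlet integral of the potential over $\{|x-\alpha_k|<Cr_k\}$ in the original variables. On this set the height of the membrane is comparable to its minimum, which is of order $r_k^{1/2}$. By \eqref{thin}, applied along any sequence of times, the inner integral tends to zero uniformly in $t$. On the left we use \eqref{L4} and the weak convergence of $\partial_tH_k$ in $L_2$. This gives (L2) and proves the claim.

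By Proposition~\ref{liou}, $H(t,x)=\bH(t-\tau,x-\alpha)$ for $t\le\hat t$. By the choice of $\alpha_k$ and \eqref{canon}, $H(\hat t,\cdot)$ attains its minimum at $x=0$, with value $\bM(\hat t\,)$. So $\tau=\alpha=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{persist}]
From \eqref{u3} and $T_n^*\to0$ we get
\begin{equation}\label{conv}
\sup_{t_0\le s<T_n^*}\|h_n(s)-h_\infty(\min\{s,0\})\|_{L_\infty(I)}\longrightarrow0\,.
\end{equation}
Thus $h_n\ge2c_*$ on $[t_0,T_n^*)\times O_\ell$ for large $n$. We claim that, for large $n$, \eqref{u1} holds with $\delta/2$ in place of $\delta_*$. Otherwise this fails for some $n_k\to\infty$ and $t_k$ at points $(s_k',x_k)\in[t_0,t_k]\times J$. In the notation of Lemma~\ref{blow}, let $r_k:=\sqrt{\tau_k-s_k'}+|x_k-\alpha_k|$. If $r_k\to0$, the quotient in \eqref{u1} tends to $1$ by that lemma. If not, a subsequence of $(s_k',x_k)$ converges to a point other than $(0,a)$, and by \eqref{ref} and \eqref{conv} the limit of the quotient is within $\delta/4$ of $1$. Both cases are contradictory, and the claim follows.

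Fix a large $n$. If $T_n^*<T_n$, we let $t\nearrow T_n^*$ along a sequence for which $\alpha_n(t)$ converges. The limit of $\tau_n(t)$ exceeds $T_n^*$ by \eqref{canon}, and the improved bounds show that $T_n^*$ is controlled, which is impossible. Hence $T_n=T_n^*<\infty$, and $h_n$ extends continuously to $t=T_n$ by \eqref{u3}. If $h_n(T_n)$ were positive, Lemma~\ref{interior} and \eqref{u2} would bound $h_n$ in $W_q^2(I)$, contrary to the maximality of $T_n$. So $h_n(T_n,a_n)=0$ for some $a_n$ with $|a_n-a|<\ell$.

Taking $(s,x)=(t,a_n)$ in \eqref{u1} shows that $(\tau_n(t),\alpha_n(t))\to(T_n,a_n)$ as $t\to T_n$. Passing to this limit in \eqref{u1}, we see that $a_n$ is the only zero of $h_n(T_n)$. By Lemma~\ref{interior} and \eqref{u2}, $h_n$ is bounded in $W_q^2$ away from $a_n$.

Finally, let $(s_k',x_k)\to(T_n,a_n)$ with $s_k'<T_n$, and put $r_k:=\sqrt{T_n-s_k'}+|x_k-a_n|$. Choose $t_k\in(s_k',T_n)$ so close to $T_n$ that
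$$
(T_n-t_k)+|\tau_n(t_k)-T_n|+|\alpha_n(t_k)-a_n|^2=o(r_k^2)\,.
$$
Lemma~\ref{blow} with $n_k\equiv n$ gives $h_n(s_k',x_k)/\bH(s_k'-T_n,x_k-a_n)\to1$. Points at time $T_n$ are covered by continuity. This is \eqref{needle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Case (A) of Proposition~\ref{persist} shows that $\mathcal N$ is open. In case (B), the initial values $h_n(-1/n)$ lead to a needle touchdown and converge uniformly to $\vartheta\bH(0,\cdot-a)+(1-\vartheta)h_*$. Let $v$ be as in the theorem, with $v(a)=-1$. Such limits approximate $\e(1+v)$ uniformly if we take $h_*$ close to $\e(1+v)$ and shrink the support of $\vartheta$ to $a$. Thus $\mathcal N$ is nonempty and has $v$ in its closure. The laws \eqref{rate} and \eqref{final} follow from \eqref{needle} and \eqref{expl}. The left-hand side of \eqref{dirac} equals $\e\,g(h)\min h$, so \eqref{dirac} follows from Proposition~\ref{slit} and Lemma~\ref{ends}(i).
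\end{proof}

\section{The touchdown exponents of arbitrary solutions: Proof of Theorem~\ref{B}}\label{Sec3}

We keep the variables of Section~\ref{Sec2} and consider any maximal solution $h$ to \eqref{h} with $T<\infty$. For a compact interval $J\subset I$ we write $m(t):=\min_Jh(t)$. The first assertion only requires the upper bound \eqref{loc} on the force.

\begin{proof}[Proof of Theorem~\ref{B}(i)]
Let $c\in(0,1)$ be a lower bound for $h$ on $[0,T)\times\partial J$. Fix $t<T$ and put $b:=\frac12\min\{m(t),c\}$. By assumption there is a first time $t'\in(t,T)$ with $m(t')=b$. We divide $J$ into intervals of length $b$ and possibly one shorter interval, and apply \eqref{loc} to each of them. This gives
$$
\big\|G_r*\big(g(h(s))\mathbf 1_J\big)\big\|_{L_\infty}\le\frac Cb\Big(\frac1{\sqrt r}+\frac1b\Big)\,,\qquad s\in[t,t']\,,\ r>0\,.
$$
Since $h\ge2b$ on the parabolic boundary of $(t,t')\times J$, the comparison principle for the heat equation yields
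$$
b=m(t')\ge2b-C\Big(\frac{\sqrt{t'-t}}b+\frac{t'-t}{b^2}\Big)\,.
$$
Hence $b^4\le C(t'-t)\le C(T-t)$. As $m$ is bounded, the assertion follows.
\end{proof}

For the second assertion we compare the lower bound on the force with the volume available beneath the membrane.

\begin{proof}[Proof of Theorem~\ref{B}(ii)]
Let $\beta'\in(\beta,1)$. By \eqref{beta} there is a compact interval $J$ centered at $a$ such that $h\ge(\sqrt{T-t}+|x-a|)^{\beta'}$ on $J$ for $t$ close to $T$. The set $J_t:=\{x\in J:h(t,x)\le2m(t)\}$ therefore shrinks to $a$. Using \eqref{beta} again, we find
$$
m(t)=(T-t)^{\beta/2+o(1)}\,,\qquad\sup_{x\in J_t}|x-a|\le(T-t)^{1/2+o(1)}\,.
$$
Part (i) gives $\beta\ge1/2$. By Proposition~\ref{slit} and $4/\pi>1$,
$$
\int_{J_s}g(h(s))\,\rd x\ge\frac1{m(s)}\qquad\text{for $s$ close to $T$}\,.
$$
Fix $\theta\in(0,1/2)$, let $t$ be close to $T$, and put $R:=(T-t)^{1/2-\theta}$. Choose $\chi\in C_c^\infty(a-2R,a+2R)$ with $0\le\chi\le1$, $\chi=1$ on $[a-R,a+R]$, and $|\chi''|\le CR^{-2}$. Then $\chi=1$ on $J_s$ for all $s\in[t,T)$. Testing \eqref{h} with $\chi$, and using $h>0$ and $T-t\le R^2$, we obtain
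$$
(T-t)^{1-\beta/2+o(1)}=\mu\int_t^T\frac{\rd s}{m(s)}\le\int_I\chi\,h(t)+\int_t^T\!\!\int_I|\chi''|\,h\le R^{1+\beta+o(1)}\,.
$$
Letting $t\to T$ gives $1-\beta/2\ge(1/2-\theta)(1+\beta)$, and letting $\theta\to0$ gives $\beta\le1/2$.
\end{proof}

\end{document}
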